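\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\Inv}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{A positive, conservative and entropic discretization of the Boltzmann equation with spectral accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
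\maketitle

\begin{abstract}
We construct a discrete velocity model for the Boltzmann equation that is spectrally accurate. It lives on a finite Cartesian grid of mesh size $h$, preserves positivity, conserves mass, momentum and energy, and satisfies the H-theorem, with no filtering or post-processing. For analytic distributions its consistency error on bounded velocity sets is $\exp(-ch^{-1/2})$. We prove that this root-exponential rate is optimal among all quadratic schemes on the grid with these properties. For smooth solutions, the model converges faster than any power of $h$ to the untruncated Boltzmann equation. The convergence is uniform in time for large space homogeneous data. For inhomogeneous solutions near equilibrium it is uniform in time and, for well-prepared flows, in the Knudsen number.
\end{abstract}

\section{Introduction}
The Boltzmann equation keeps the distribution function non-negative, conserves mass, momentum and energy, and dissipates entropy. These properties determine its long-time behavior and its fluid limits. It is a long-standing goal to retain all of them in a deterministic scheme without giving up spectral accuracy; see the discussions in \cite{CFY,CLL}.

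The Fourier spectral method \cite{PR} has the accuracy but conserves only mass. The other moments can be restored by a constrained projection \cite{AGT,PRey}. Filtering gives positivity and an H-theorem, at the cost of second-order accuracy and without momentum or energy conservation \cite{CFY}. Cai, Lin and Lin \cite{CLL} proved that positivity and moments can be imposed together by a spectrally accurate projection, which they apply after each time step. That projection does not by itself give an H-theorem. Convergence of Fourier methods for the space homogeneous equation is studied in \cite{FM,HQY} for the periodized problem and in \cite{AGT,GHL} for the problem in the whole space. The schemes in these four works do not preserve positivity.

Discrete velocity models have all the structural properties, but only a sparse set of collisions fits on the grid, and this limits their accuracy. For the classical models, the proved rates are below first order in three dimensions \cite{PSB,PH} and logarithmic in two \cite{FKW}. Closest to the present work are the lattice version of the Carleman representation due to Panferov and Heintz \cite{PH}, its restriction to a few lattice directions by Mouhot, Pareschi and Rey \cite{MPR}, and the framework of Brechtken and Sasse \cite{Br,BS} for lattice models of higher, prescribed algebraic order.

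In this work we show that structure and spectral accuracy are compatible, and we determine the price of the structure for analytic data. The idea is to impose positivity and moment conditions once, on the collision measure, rather than repeatedly on the solution. Every collision of bounded size lies within $O(\sqrt h)$ of an exact collision of the grid, and this yields non-negative rates that resolve frequencies up to order $h^{-1/2}$. Conversely, the exact collisions leave gaps of size $\sqrt h$, and a structure-preserving quadratic scheme cannot use any others. We then use the structure to prove long-time error estimates.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:rates} constructs the model, Sections~\ref{sec:acc} and~\ref{sec:lower} prove its accuracy and optimality, and Sections~\ref{sec:large} and~\ref{sec:kn} prove convergence of solutions. Section~\ref{sec:concl} concludes.

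\section{Main results}\label{sec:main}

\subsection{Structure-preserving quadratic schemes}
Let $d\ge2$ and $\jb v=(1+|v|^2)^{1/2}$. We assume that the collision kernel is measurable and satisfies
\begin{equation}\label{eq:B}
b_0|g|^\gamma\le B(|g|,\cos\theta)\le b_1|g|^\gamma,\qquad b_0>0,\quad 0\le\gamma\le1 .
\end{equation}
This covers hard spheres, variable hard spheres and the Maxwell kernel used in \cite{CLL}. Symmetrizing $B$ does not change the quadratic collision operator, so we take $B$ even in $\cos\theta$. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ for a two-sided bound. Constants may depend on $d$, $B$ and the fixed parameters of the statement at hand, but never on $h$ or on the Knudsen number.

The four velocities of a collision form a rectangle:
\[
v,\quad v'=v+\xi,\quad v_*'=v+\eta,\quad v_*=v+\xi+\eta,\qquad z=(\xi,\eta)\in\cC:=\{\xi\cdot\eta=0\}\subset\R^{2d}.
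\]
With the usual abbreviations $f'=f(v')$ and so on, the collision operator is
\[
Q(f)(v)=\int_{\cC}(f'f'_*-ff_*)\dd\mu(z).
\]
Here $\mu$ is the image of the measure $W_\omega(g)\dd g\dd\omega$ on $\R^d\times\Sp$ under the map
\[
z(\omega,g)=\big((g\cdot\omega)\omega,\;g-(g\cdot\omega)\omega\big),
\]
where, with $\hat g=g/|g|$,
\begin{equation}\label{eq:W}
W_\omega(g)=|2\hat g\cdot\omega|^{d-2}B\big(|g|,1-2(\hat g\cdot\omega)^2\big)\asymp|g\cdot\omega|^{d-2}|g|^{\gamma+2-d}.
\end{equation}
The measure $\mu$ is invariant under the group $G$ of order eight generated by $(\xi,\eta)\mapsto(-\xi,\eta)$ and $(\xi,\eta)\mapsto(\eta,\xi)$. Let $\Inv=\operatorname{span}\{1,v_1,\dots,v_d,|v|^2\}$. On a finite velocity set, a \emph{Maxwellian} is a function $e^\psi$ with $\psi\in\Inv$.

\begin{definition}
A \emph{quadratic scheme} on a finite set $V\subset h\Z^d$ is a map $\cQ:\R^V\to\R^V$ whose components are quadratic forms. It is \emph{structure-preserving} if
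\begin{itemize}
\item[(P1)] $\cQ(f)(v)\ge0$ whenever $f\ge0$ and $f(v)=0$ (positivity);
\item[(P2)] $\sum_V\cQ(f)\psi=0$ for all $f$ and all $\psi\in\Inv$ (conservation);
\item[(P3)] $\sum_V\cQ(f)\log f\le0$ for all $f>0$ (H-theorem).
\end{itemize}
\end{definition}

Our scheme is a discrete velocity model in the classical sense. Let
\[
V_h=\{v\in h\Z^d:|v|\le h^{-1/2}\},\qquad \cC_h=\cC\cap h\Z^{2d}.
\]
Let $\chi(v,z)=1$ if $v,v_*,v',v'_*$ all lie in $V_h$, and $\chi(v,z)=0$ otherwise. Given rates $\Gamma_h$ on $\cC_h$, set
\begin{equation}\label{eq:Qh}
Q_h(f)(v)=\sum_{z\in\cC_h}\Gamma_h(z)\chi(v,z)\,(f'f'_*-ff_*),\qquad v\in V_h .
\end{equation}

\subsection{Spectral accuracy and its limit}
We measure finite smoothness by $\|f\|_{r,k}=\max_{|\alpha|\le r}\sup_v\jb v^k|\partial^\alpha f(v)|$. For $0<a<1$, let $\cA_a$ be the space of real functions on $\R^d$ that extend holomorphically to
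\[
U_a=\{w\in\mathbb C^d:|\operatorname{Im}w|<a\jb{\operatorname{Re}w}\}\quad\text{with}\quad\|f\|_{\cA_a}=\sup_{U_a}e^{a|\operatorname{Re}w|}|f(w)|<\infty .
\]
It contains all finite sums of polynomials times isotropic Gaussians, such as the BKW solution.

\begin{theorem}\label{thm:acc}
For all sufficiently small $h$ there are $G$-invariant rates $\Gamma_h\ge0$, depending only on $h$, $d$ and $B$, with the following properties.
\begin{itemize}
\item[(i)] $Q_h$ is structure-preserving, and its positive steady states are exactly the Maxwellians.
\item[(ii)] For all integers $r,k\ge0$, all $f\in C^r(\R^d)$ and all $v\in V_h$,
\[
\jb v^k|Q_h(f)(v)-Q(f)(v)|\le C_{r,k}\,h^{r/2}\,\|f\|_{r,k+r+d+2}^2 .
\]
\item[(iii)] For all $0<a<1$, $f\in\cA_a$ and $v\in V_h$,
\[
|Q_h(f)(v)-Q(f)(v)|\le C_a\exp\big(-c_a h^{-1/2}/\jb v\big)\,\|f\|_{\cA_a}^2,\qquad c_a>0 .
\]
\end{itemize}
\end{theorem}

Fourier approximation of analytic periodic functions converges like $e^{-c/h}$. The next theorem shows that the square root in (iii) is forced by (P1)--(P3).

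\begin{theorem}\label{thm:lower}
Let $0<a<1$. There is a constant $C$ such that the following holds for $0<h\le1$. For every finite $V\subset h\Z^d$ containing $0$ and every structure-preserving quadratic scheme $\cQ$ on $V$, there is a non-negative $f\in\cA_a$ with $\|f\|_{\cA_a}=1$ and
\[
|\cQ(f)(0)-Q(f)(0)|\ge\exp(-Ch^{-1/2}).
\]
\end{theorem}

\subsection{Convergence of solutions}
For $x\in\T^d$ and a Knudsen number $0<\ve\le1$, we compare
\begin{align}
\ve\partial_tf+v\cdot\nabla_xf&=\ve^{-1}Q(f),&&v\in\R^d,\label{eq:BE}\\
\ve\partial_tf_h+v\cdot\nabla_xf_h&=\ve^{-1}Q_h(f_h),&&v\in V_h,\qquad f_h(0)=f(0)|_{V_h}.\label{eq:DVM}
\end{align}
We always assume $f\ge0$. By Theorem~\ref{thm:acc}(i), a bounded solution $f_h$ is non-negative, conserves total mass, momentum and energy, and has non-increasing entropy. The first two results need no smallness.

\begin{theorem}\label{thm:finite}
Let $\ve=1$, $r\ge1$, $\beta>0$ and $T<\infty$. Let $f$ be a classical solution of \eqref{eq:BE} on $[0,T]$ with $|\partial_v^\alpha f|\le Ae^{-2\beta|v|^2}$ for $|\alpha|\le r$. Then for small $h$ the solution $f_h$ exists on $[0,T]$, and
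\[
|f_h-f|\le Ch^{r/2}e^{-\beta|v|^2/2}\quad\text{on }[0,T]\times\T^d\times V_h .
\]
\end{theorem}

\begin{theorem}\label{thm:hom}
Let $\ve=1$ and $B=b_0|g|^\gamma$ with $0<\gamma\le1$. Let $f$ be the energy-conserving space homogeneous solution whose initial value is a non-negative Schwartz function. Then for every $k\ge0$,
\[
\sup_{t\ge0}\ \max_{v\in V_h}\ \jb v^k|f_h(t,v)-f(t,v)|\le C_kh^k .
\]
\end{theorem}

For the last result, let $M=(2\pi)^{-d/2}e^{-|v|^2/2}$ and write $f=M(1+\ve\phi)$ and $f_h=M(1+\ve\phi_h)$. Let $u=\int vM\phi\dd v$, and let $\phi^\perp$ be the component of $\phi$ orthogonal to $\Inv$ in $L^2(M\dd v)$. Fix $s>d/2$ and put
\[
\tn\phi_m=\max_{|\alpha|\le m}\sup_v\ \jb v^m\|\partial_v^\alpha(M^{1/2}\phi)(\cdot,v)\|_{H^{s+1}(\T^d)} .
\]

\begin{theorem}\label{thm:kn}
There is $c_0=c_0(d,s,B)>0$, and for every $k\ge0$ there is an integer $m$, such that the following holds. Let $f$ solve \eqref{eq:BE} on $[0,T)$, $T\le\infty$, and assume that
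\begin{itemize}
\item[(H1)] $\displaystyle\sup_{t<T}\tn\phi_m^2+\int_0^T\big(\tn\phi_m^2+\ve^{-2}\tn{\phi^\perp}_m^2\big)\dd t\le A^2$, where $\ve A\le c_0$;
\item[(H2)] either $\ve\ge\exp(-h^{-1/2})$, or the flow is well prepared: $\int_0^T\|\operatorname{div}u\|_{H^s}^2\dd t\le\ve^2A^2$.
\end{itemize}
Then for $h\le h_0$ the solution $f_h$ exists on $[0,T)$, and
\[
\sup_{t<T}\Big(h^d\sum_{v\in V_h}M(v)\,\|(\phi_h-\phi)(t,\cdot,v)\|_{H^s}^2\Big)^{1/2}\le Ch^k .
\]
The constants $h_0>0$ and $C$ depend on $k$ and $A$, but not on $\ve$ or $T$.
\end{theorem}

Condition (H1) concerns only the exact solution. It is the type of bound produced for small data by the weighted energy method of Guo \cite{Guo}. When $\ve$ is small, $A$ may be large.

\section{On the collision rates}\label{sec:rates}

\subsection{Positive cubature}
The following duality argument is due to Mhaskar, Narcowich and Ward \cite{MNW}.

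\begin{lemma}\label{lem:HB}
Let a measure space $(Y,\nu)$ be partitioned into countably many cells $Y_j\ni y_j$ of mass $m_j\in(0,\infty)$. Let $\mathcal P$ be a linear space of real integrable functions such that
\begin{equation}\label{eq:osc}
\sum_j\int_{Y_j}|p-p(y_j)|\dd\nu\le\frac14\int_Y|p|\dd\nu,\qquad p\in\mathcal P .
\end{equation}
Then there are weights $w_j\in[\frac23m_j,\frac43m_j]$ with $\sum_jw_jp(y_j)=\int p\dd\nu$ for all $p\in\mathcal P$.
\end{lemma}

\begin{proof}
By \eqref{eq:osc}, $\frac34\int|p|\le\sum m_j|p(y_j)|<\infty$, and hence
$|\int p-\sum m_jp(y_j)|\le\frac13\sum m_j|p(y_j)|$.
The quadrature error is therefore a functional of norm at most $\frac13$ on a subspace of the weighted space $\ell^1(m)$. By the Hahn--Banach theorem it equals $\sum m_ju_jp(y_j)$ with $|u_j|\le\frac13$. Take $w_j=m_j(1+u_j)$.
\end{proof}

\subsection{Construction of the rates}
Let $q=\lceil h^{-1/2}\rceil$. We use the directions and lattices
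\[
\mathcal D_h=\{n/|n|:n\in\Z^d,\ |n|_\infty=q\},\qquad
\Lambda_\omega=(h\Z^d\cap\R\omega)\oplus(h\Z^d\cap\omega^\perp),\quad\omega\in\mathcal D_h .
\]
By construction, $z(\omega,\lambda)\in\cC_h$ for all $\lambda\in\Lambda_\omega$.

Radial projection from the surface of a cube to the sphere is bi-Lipschitz. Hence the Voronoi cells of $\mathcal D_h$ have diameter $\lesssim\sqrt h$ and area $\asymp h^{(d-1)/2}$. If $\omega=n/|n|$ and $|n_i|=q$, then $\Lambda_\omega$ contains the $d$ independent vectors $hn$ and $h(n_ie_j-n_je_i)$, $j\ne i$, all of length $\lesssim hq$. Hence the Voronoi cells of $\Lambda_\omega$ also have diameter $\lesssim\sqrt h$. The choice of $q$ balances these two resolutions.

\begin{lemma}\label{lem:weights}
There is $c_1>0$ such that the following holds for small $h$, with $\Omega=c_1h^{-1/2}$.
\begin{itemize}
\item[(a)] There are weights $\sigma_\omega$ such that $\sum_{\mathcal D_h}\sigma_\omega p(\omega)=\int_{\Sp}p\dd\omega$ for all polynomials $p$ of degree at most $\Omega$.
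\item[(b)] For each $\omega\in\mathcal D_h$ there are weights $w_\omega(\lambda)$ such that $\sum_{\Lambda_\omega}w_\omega(\lambda)p(\lambda)=\int_{\R^d}pW_\omega\dd g$ for all continuous $p$ with $\jb g^{d+2}p$ bounded and $\hat p$ supported in the ball of radius $\Omega$.
\end{itemize}
Each weight lies between $\frac23$ and $\frac43$ times the mass of its Voronoi cell, measured by $\dd\omega$ in (a) and by $W_\omega\dd g$ in (b).
\end{lemma}

\begin{proof}
In both cases we verify \eqref{eq:osc}.

(a) Spherical polynomials of degree at most $\Omega$ have a reproducing kernel whose gradient is $\lesssim\Omega^d(1+\Omega\operatorname{dist}(\omega,\omega'))^{-d}$; see \cite[Section~2.6]{DX}. This majorant has integral $\lesssim\Omega$ over $\Sp$, and it varies by a bounded factor on each cell. The left side of \eqref{eq:osc} is thus $\lesssim\sqrt h\,\Omega\int|p|=c_1\int|p|$, which suffices for small $c_1$.

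(b) Rotate so that $\omega=e_1$, and rescale so that $\Omega=1$. Up to a constant factor, the rescaled weight $W$ satisfies the two-sided bound in \eqref{eq:W} with the same constants. The cells now have diameter $\lesssim c_1$. Put
\[
\overline W(g)=(1+|g_1|)^{d-2}(1+|g|)^{\gamma+2-d}.
\]
Then $W\lesssim\overline W\lesssim\jb g$ and $\overline W(g+y)\le(1+|y|)^{2d}\,\overline W(g)$. Write $p=p*\zeta$ with a fixed Schwartz function $\zeta$. By Fubini's theorem, for $0<\tau<1$,
\[
\int\sup_{|y|\le1}|\nabla p(g+y)|\,W(g)\dd g\lesssim\int|p|\overline W,\qquad
\int_{|g_1|<\tau}|p|\overline W\lesssim\tau\int|p|\overline W .
\]
Fix $\tau$ so small that the slab $|g_1|<\tau$ carries at most half of $\int|p|\overline W$. Outside the slab, $\overline W\lesssim W$. Hence $\int|p|\overline W\lesssim\int|p|W$, and the left side of \eqref{eq:osc} is $\lesssim c_1\int|p|W$.
\end{proof}

We now define
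\begin{equation}\label{eq:Gamma}
\widetilde\Gamma_h=\sum_{\omega\in\mathcal D_h}\sum_{\lambda\in\Lambda_\omega}\sigma_\omega w_\omega(\lambda)\,\delta_{z(\omega,\lambda)},\qquad
\Gamma_h=\text{the average of $\widetilde\Gamma_h$ over $G$}.
\end{equation}
In particular $\Gamma_h\ge\frac18\widetilde\Gamma_h\ge0$.

\begin{remark}
The weights $\sigma_\omega$ solve a finite system of moment equations with box constraints. They can be precomputed by a quadratic program like that of \cite{CLL}. For hard spheres in $d=3$, normalized so that $W_\omega=|g\cdot\omega|$, the other weights are explicit. Let $\ell$ be the spacing of $h\Z^3\cap\R\omega$ and $\alpha$ the cell area of $h\Z^3\cap\omega^\perp$. Poisson summation shows that one may take
\[
w_\omega(j\ell\omega+\eta)=\alpha\ell^2\Big(|j|+\frac1{2\pi}\int_{-\pi}^{\pi}\Big[\frac1{2\sin^2(t/2)}-\frac2{t^2}\Big]\cos(jt)\dd t\Big).
\]
The bracket lies in $[\frac16,\frac3{10}]$, so these weights satisfy the bounds of Lemma~\ref{lem:weights}.
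\end{remark}

\section{Proof of Theorem \ref{thm:acc}}\label{sec:acc}
Write $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$ and $\Sigma_h[F]=h^d\sum_{v,z}\Gamma_h(z)\chi(v,z)F(v,z)$. Since $\Gamma_h$ is $G$-invariant, $\Sigma_h$ is unchanged by the substitutions $(v,\xi,\eta)\mapsto(v',-\xi,\eta)$ and $(v,\xi,\eta)\mapsto(v_*,-\xi,-\eta)$. These reverse the collision and exchange the particles, respectively. Therefore
\begin{equation}\label{eq:weak}
h^d\sum_{V_h}Q_h(f)\phi=\tfrac12\Sigma_h[ff_*\Delta\phi]=-\tfrac14\Sigma_h[(f'f'_*-ff_*)\Delta\phi].
\end{equation}
For functions on $V_h$ put
\[
(\phi,\psi)=h^d\sum_{V_h}M\phi\psi,\qquad\|\phi\|^2=(\phi,\phi),\qquad D(\phi)=\tfrac14\Sigma_h[MM_*(\Delta\phi)^2],
\]
and let $P$ be the orthogonal projection onto $\Inv$ for this inner product.

Let $\mathcal X$ consist of the $2d$ partial derivatives on $\R^{2d}$ and the standard generators of the rotations $(\xi,\eta)\mapsto(O\xi,O\eta)$, $O\in SO(d)$. For $F\in C^r(\R^{2d})$ define
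\[
[F]_r=\max_{0\le j\le r}\ \max_{X_1,\dots,X_j\in\mathcal X}\ \sup_{z\in\cC}\ \jb z^{d+2}|X_1\cdots X_jF(z)| .
\]
The proof rests on the following estimates.
\begin{itemize}
\item The collision frequency is bounded: for all $v\in\R^d$,
\begin{equation}\label{eq:freq}
\sum_z\Gamma_h(z)\jb{v_*}^{-d-2}\lesssim\jb v^\gamma .
\end{equation}
Taking $v=0$ and using $|\xi+\eta|=|z|$ gives $\sum_z\Gamma_h(z)\jb z^{-d-2}\lesssim1$.
\item The rates form a cubature of every order. With $C$ independent of $r$,
\begin{equation}\label{eq:cub}
\Big|\int F\dd\mu-\sum_z\Gamma_h(z)F(z)\Big|\le C^{r+1}h^{r/2}[F]_r .
\end{equation}
\item The form $D$ is coercive. With $\kappa=3d+8$,
\begin{gather}
\|\jb v^{\gamma/2}\phi\|^2\lesssim D(\phi)+\|\phi\,1_{|v|\le R}\|^2\quad\text{for a fixed }R,\label{eq:far}\\
\|\phi-P\phi\|^2\lesssim h^{-\kappa}D(\phi).\label{eq:gap}
\end{gather}
\end{itemize}

\subsection{Proofs of \eqref{eq:freq} and \eqref{eq:cub}}
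An element of $G$ maps $z(\omega,\lambda)$ to a point with $\xi+\eta=O\lambda$, where $O$ is orthogonal and independent of $\lambda$. By the upper bound in Lemma~\ref{lem:weights},
\[
\sum_\lambda w_\omega(\lambda)\jb{v+O\lambda}^{-d-2}\lesssim\int|g|^\gamma\jb{v+Og}^{-d-2}\dd g\lesssim\jb v^\gamma .
\]
Summing over $\omega$ gives \eqref{eq:freq}.

Both $\mu$ and $[\,\cdot\,]_r$ are $G$-invariant, so it suffices to prove \eqref{eq:cub} for $\widetilde\Gamma_h$. Put $F_\omega(g)=F(z(\omega,g))$ and $I(\omega)=\int F_\omega W_\omega\dd g$. The error equals
\begin{equation}\label{eq:split}
\Big(\int I\dd\omega-\sum_\omega\sigma_\omega I(\omega)\Big)+\sum_\omega\sigma_\omega\Big(\int F_\omega W_\omega\dd g-\sum_\lambda w_\omega(\lambda)F_\omega(\lambda)\Big).
\end{equation}

For the second term we use the norm $\|p\|_{0,d+2}$, in which the error of the rule in Lemma~\ref{lem:weights}(b) is a uniformly bounded functional. Let $S$ be convolution with $\Omega^d\zeta(\Omega\,\cdot)$, where $\zeta$ is a real Schwartz function of integral one with $\hat\zeta$ supported in the unit ball. Then $\|(1-S)p\|_{0,d+2}\lesssim\Omega^{-1}\|\nabla p\|_{0,d+2}$. Since $S$ commutes with derivatives and $g\mapsto z(\omega,g)$ is a linear isometry into $\cC$, iteration gives
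\[
\|(1-S)^rF_\omega\|_{0,d+2}\le(C/\Omega)^r[F]_r .
\]
The function $F_\omega-(1-S)^rF_\omega$ is in the range of $S$, so the rule integrates it exactly. This bounds the second term of \eqref{eq:split}.

For the first term we use the Jackson kernel
\begin{equation}\label{eq:J}
J_n(\cos\theta)=\Big(\frac{\sin(n\theta/2)}{n\sin(\theta/2)}\Big)^{2d+2}.
\end{equation}
It is a polynomial in $\cos\theta$ of degree $(d+1)(n-1)$. For $0\le\theta\le\pi$ it satisfies $0\le J_n\le1$ and $J_n\lesssim(1+n\theta)^{-2d-2}$, and $J_n\gtrsim1$ for $\theta\le1/n$. Take $n=\lfloor\Omega/(d+1)\rfloor$, and now let $S$ be the averaging operator on $\Sp$ with kernel proportional to $J_n(\omega\cdot\omega')$. It commutes with rotations, maps into polynomials of degree at most $\Omega$, and satisfies $\|(1-S)I\|_\infty\lesssim\Omega^{-1}\|\nabla I\|_\infty$. Moreover,
\[
I(O\omega)=\int F(Oz(\omega,g))\,W_\omega(g)\dd g ,
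\]
so any product of at most $r$ rotation generators applied to $I$ is $\lesssim[F]_r$. No smoothness of $B$ is needed here. Hence $\|(1-S)^rI\|_\infty\lesssim(C/\Omega)^r[F]_r$, and we conclude as before using Lemma~\ref{lem:weights}(a). \qed

\subsection{Proofs of \eqref{eq:far} and \eqref{eq:gap}}
For $v\in V_h$ with $|v|>R\ge8$, let $Z(v)$ be the set of $z\in\cC_h$ with $|v_*|\le1$ and $|v'|,|v'_*|\le0.9|v|$. On this set $\chi=1$. It contains $z(\omega,\lambda)$ whenever $|v+\lambda|\le1$ and the angle between $\omega$ and $v$ lies in $[40^\circ,50^\circ]$. For small $h$, the cells of these $\omega$ cover a fixed band of the sphere. The cells of these $\lambda$ cover the ball $|v+g|\le\frac12$, where $W_\omega\gtrsim|v|^\gamma$. By the lower bounds in Lemma~\ref{lem:weights},
\[
\sum_{z\in Z(v)}\Gamma_h(z)\gtrsim|v|^\gamma .
\]
Multiply the inequality $\phi^2\lesssim(\Delta\phi)^2+\phi'^2+\phi_*'^2+\phi_*^2$ by $h^dM(v)\Gamma_h(z)$, and sum over $|v|>R$ and $z\in Z(v)$. The first term on the right contributes $\lesssim D(\phi)$, because $M_*\gtrsim1$. For $y\in\{v',v'_*,v_*\}$ we have $|y|\le0.9|v|$ and $|z|\le2|v|$, so that $M(v)\lesssim R^{-1}\jb z^{-d-2}M(y)$. For fixed $z$, the map $v\mapsto y$ is a translation. By \eqref{eq:freq}, the other three terms therefore contribute $\lesssim R^{-1}\|\phi\|^2$. Taking $R$ large proves \eqref{eq:far}.

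For \eqref{eq:gap} we use the smallest collisions, namely $(he_i,he_j)$ and $(h(e_i+e_j),h(e_i-e_j))$ with $i\ne j$. Both have the form $z(\omega,\lambda)$ with $\omega\in\mathcal D_h$. The cell of $\lambda$ contains the ball of radius $h/2$ about $\lambda$, on which $W_\omega\gtrsim h^\gamma$. Their rates are thus $\gtrsim h^{(d-1)/2+d+\gamma}\ge h^{2d}$. Let $\delta$ be the maximum of $|\Delta\phi|$ over such collisions inside the cube $[-R,R]^d$. Then $\delta^2\lesssim h^{-3d}D(\phi)$ for small $h$.

Put $\phi_i(t)=\phi(te_i)-\phi(0)$. Summing over collisions of the first type gives, in the cube,
\[
\phi(v)=\phi(0)+\sum_i\phi_i(v_i)+O(h^{-2}\delta).
\]
The second type then shows that, for $i\ne j$, any second difference of $\phi_i$ equals any second difference of $\phi_j$ up to $O(h^{-2}\delta)$. All these second differences are therefore within $O(h^{-2}\delta)$ of one constant. Summing twice, we find $\psi\in\Inv$ with $|\phi-\psi|\lesssim h^{-4}\delta$ in the cube. Applying \eqref{eq:far} to $\phi-\psi$ gives \eqref{eq:gap}. \qed

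\subsection{Completion of the proof}
(i) Property (P1) holds because $\Gamma_h\ge0$, and (P2) and (P3) follow from \eqref{eq:weak}. Maxwellians are steady term by term. If $f>0$ is steady, then \eqref{eq:weak} with $\phi=\log f$ forces $\Delta\log f=0$ wherever $\Gamma_h\chi>0$. Thus $D(\log f)=0$, and $\log f\in\Inv$ by \eqref{eq:gap}.

(ii) For $z\in\cC$ let
\[
E=(1+|v|^2+|v_*|^2)^{1/2}=(1+|v'|^2+|v'_*|^2)^{1/2}.
\]
Then $\jb v+\jb z\lesssim E\le\min(\jb v\jb{v_*},\jb{v'}\jb{v'_*})$. On the grid, $\chi=0$ implies $E>h^{-1/2}$. So \eqref{eq:freq} and \eqref{eq:cub} give, for $v\in V_h$,
\begin{equation}\label{eq:cons}
\Big|\int F\dd\mu-\sum_z\Gamma_h\chi F\Big|\le C^{r+1}h^{r/2}[F]_r+C\sup_{z\in\cC,\ E>h^{-1/2}}\jb z^{d+2}|F(z)| .
\end{equation}
Take $F=f'f'_*-ff_*$ with $\|f\|_{r,k+r+d+2}=1$. On $\cC$, the partial derivatives of $F$ of order at most $r$ are $\lesssim E^{-k-r-d-2}$, and each rotation generator costs at most a factor $\jb z$. Both terms in \eqref{eq:cons} are thus $\lesssim h^{r/2}\jb v^{-k}$.

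(iii) Take the same $F$ with $\|f\|_{\cA_a}=1$. Then $|F|\lesssim e^{-aE}$ on $\cC$, so the last term of \eqref{eq:cons} is $\lesssim\exp(-\frac a2h^{-1/2})$.

For $j\le r$, the value $X_1\cdots X_jF(z)$ is the mixed derivative at $t=0$ of $F$ composed with the flows of $X_1,\dots,X_j$ for times $t_1,\dots,t_j$. Allow complex times $|t_i|\le\tau/r$, where $\tau=c/\jb v$. Each argument $y\in\{v',v'_*,v_*\}$ then moves by $\lesssim\tau\jb{y-v}\lesssim c\jb y$. For small $c=c(a)$ it stays in $U_a$, and the composed function is $\lesssim e^{-aE/2}$. Cauchy's estimate gives $[F]_r\lesssim(r/\tau)^r$, uniformly in $r$. The first term of \eqref{eq:cons} is therefore $\lesssim(C_1r\jb v\sqrt h)^r$. Choose $r=\lfloor(eC_1\jb v\sqrt h)^{-1}\rfloor$, with the convention $0^0=1$. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
We first show that the scheme can use only exact collisions. We then find a gap among the exact collisions and detect it with analytic functions.

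\subsection{Rigidity of structure-preserving schemes}
\begin{lemma}\label{lem:rigid}
Let $\cQ(f)(v)=\sum_{y,w\in V}A_v(y,w)f(y)f(w)$ be structure-preserving, with $A_v$ symmetric. If $y,w\ne v$, then $A_v(y,w)\ge0$, and $A_v(y,w)=0$ unless $(y-v)\cdot(w-v)=0$.
\end{lemma}

\begin{proof}
By (P2) and (P3), the function $f\mapsto\sum_V\cQ(f)\log f$ attains its maximum $0$ at every Maxwellian $f=e^\psi$. By (P2) again, its gradient there is $\cQ(f)/f$. Hence $\cQ(e^\psi)=0$ for all $\psi\in\Inv$.

Group the pairs $(y,w)$ into classes according to the values of $y+w$ and $|y|^2+|w|^2$. By linear independence of exponentials, $A_v$ sums to zero over each class. A pair $(y,y)$ is alone in its class, so $A_v(y,y)=0$. Applying (P1) to the indicator function of $\{y,w\}$ now gives $A_v(y,w)\ge0$ for $y,w\ne v$.

The quantity $(y-v)\cdot(w-v)$ is constant on each class. If it is non-zero, no pair of the class contains $v$. The coefficients of that class are then non-negative with zero sum, so they vanish.
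\end{proof}

Consequently there is a symmetric non-negative measure $\mu_A$, supported on a finite subset of $\cC_h$, such that
\begin{equation}\label{eq:err0}
\mathrm{Err}(f):=Q(f)(0)-\cQ(f)(0)=\int f(\xi)f(\eta)\dd(\mu-\mu_A)\qquad\text{whenever }f(0)=0 .
\end{equation}

\subsection{A gap among the exact collisions}
The next lemma is an instance of the familiar repulsion between rational points of a quadric.

\begin{lemma}\label{lem:hole}
There is $z_0=(\xi_0,\eta_0)\in\cC$ with $|\xi_0|\asymp|\eta_0|\asymp1$ and $\operatorname{dist}(z_0,\cC_h)\ge\sqrt h/10$.
\end{lemma}

\begin{proof}
Write points of $\cC$ as $z=(e_1+\alpha,e_2+\beta)$. The linear form $l(z)=\xi_2+\eta_1$ takes values in $h\Z$ on $\cC_h$, and the equation $\xi\cdot\eta=0$ reads $l(z)=-\alpha\cdot\beta$. Choose
\[
\alpha_0=\sqrt h\,e_2,\qquad\beta_0=(h/2-\sqrt h)\,e_1-\tfrac12\sqrt h\,e_2 .
\]
This defines $z_0\in\cC$ with $l(z_0)=h/2$ and $|(\alpha_0,\beta_0)|\le2\sqrt h$. If $z\in\cC$ and $|z-z_0|\le\sqrt h/10$, then
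$|l(z)-h/2|=|\alpha\cdot\beta-\alpha_0\cdot\beta_0|\le h/5+h/100$.
Hence $l(z)\notin h\Z$.
\end{proof}

\subsection{Completion of the proof}
Let $t(z)=e^{-|z-z_0|^2}$, $\rho(z)=|\xi|^2|\eta|^2e^{-|z|^2}$ and $t_0=e^{-h/100}$. With $J_n$ from \eqref{eq:J}, define the polynomial
\[
p(t)=(t-t_0)J_n(t)=\sum_jp_jt^j .
\]
By Lemma~\ref{lem:hole}, $t\le t_0$ on $\cC_h$. Therefore $\int p(t)\rho\dd\mu_A\le0$.

In a fixed neighborhood of $z_0$, the set $\cC$ is a smooth manifold of dimension $2d-1$, and $\rho\dd\mu$ is comparable to its surface measure, uniformly in $h$. The measure $\rho\dd\mu$ is finite. Writing $t=\cos\theta$, we have $\theta\asymp\min(|z-z_0|,1)$. The bounds on $J_n$ give
\[
\int p(t)\rho\dd\mu=(1-t_0)\int J_n\rho\dd\mu-\int(1-t)J_n\rho\dd\mu\ge c\,h\,n^{1-2d}-Cn^{-1-2d}.
\]
Take $n=\lceil C_2h^{-1/2}\rceil$ with $C_2$ large. Then
\begin{equation}\label{eq:detect}
n^{-1-2d}\le\sum_j|p_j|\,\Big|\int t^j\rho\dd(\mu-\mu_A)\Big| .
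\end{equation}

Now $t^j\rho=f_j(\xi)g_j(\eta)$, where
\[
f_j(v)=|v|^2e^{-|v|^2-j|v-\xi_0|^2},\qquad g_j(v)=|v|^2e^{-|v|^2-j|v-\eta_0|^2}.
\]
These functions are non-negative and vanish at $0$. Since $a<1$, the real part of $(w-\xi_0)\cdot(w-\xi_0)$ is bounded below on $U_a$, and likewise for $\eta_0$. Hence $\|f_j\|_{\cA_a},\|g_j\|_{\cA_a}\le C^{j+1}$. By \eqref{eq:err0},
\[
2\int t^j\rho\dd(\mu-\mu_A)=\mathrm{Err}(f_j+g_j)-\mathrm{Err}(f_j)-\mathrm{Err}(g_j).
\]
Finally, $p$ has degree $O(n)$ and $|p|\le2$ on $[-1,1]$, so its Chebyshev expansion gives $\sum|p_j|\le C^n$. By \eqref{eq:detect}, one of the functions $f\in\{f_j,g_j,f_j+g_j\}$ satisfies $|\mathrm{Err}(f)|\ge C^{-n}\|f\|_{\cA_a}^2$. \qed

\section{Proofs of Theorems \ref{thm:finite} and \ref{thm:hom}}\label{sec:large}
The system \eqref{eq:DVM} is semilinear with finitely many components. It is locally well posed in $C(\T^d)$ and in $H^s(\T^d)$, and a solution continues as long as its norm stays bounded. A priori estimates therefore suffice, here and in Section~\ref{sec:kn}.

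\subsection{Proof of Theorem \ref{thm:finite}}
By \eqref{eq:cons}, $|Q_h(f)-Q(f)|\lesssim h^{r/2}e^{-\beta|v|^2}$. Put $\beta(t)=\beta(1-\frac t{2T})$ and
\[
\Phi(t,v)=e^{\Lambda t-\beta(t)|v|^2},\qquad\delta(t)=\sup_{[0,t]\times\T^d\times V_h}|f_h-f|/\Phi .
\]
As long as $\delta\le e^{-\Lambda T}$, both $f$ and $f_h$ are bounded by $(A+1)e^{-\beta(t)|v|^2}$. Energy conservation in each collision and \eqref{eq:freq} then give
\[
|Q_h(f_h)-Q_h(f)|\le C_3\jb v\,\delta\,\Phi ,
\]
with $C_3\ge1$ independent of $\Lambda$. Choose $\Lambda$ so large that $\partial_t\Phi=(\Lambda+\frac\beta{2T}|v|^2)\Phi\ge2C_3\jb v\Phi$. Integration along characteristics yields $\delta\le\frac12\delta+Ch^{r/2}$. For small $h$ this keeps $\delta$ below $e^{-\Lambda T}$ on $[0,T]$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:hom}}
We may assume $f\not\equiv0$. Let $M_\infty$ be the Gaussian with the mass, momentum and energy of $f$. We use two known facts. The solution is bounded in every polynomially weighted Sobolev space, uniformly in $t\ge0$ \cite{MV}. It converges to $M_\infty$ exponentially fast in $L^1$ \cite{Mo}. Write $|g|_1=h^d\sum_{V_h}\jb v^2|g|$. By interpolation there is $\lambda>0$ such that
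\begin{equation}\label{eq:decay}
|f(t)-M_\infty|_1\lesssim\|f(t)-M_\infty\|_{0,d+3}\lesssim e^{-\lambda t}.
\end{equation}
The solution $f_h$ is global, because positivity and conservation of mass give $0\le f_h\lesssim h^{-d}$.

\emph{Step 1: stability.} We use an estimate that involves the moments of only one of the two solutions, in the spirit of \cite{LM}. Let $e=f-f_h$, $S=1_{e>0}$, $\psi=\jb v^2$ and $Y=ff_*-f_hf_{h*}$. Since $\Delta\psi=0$,
\[
-\psi S-\psi_*S_*\le\Delta(\psi S)\le\psi(1-S)+\psi_*(1-S_*).
\]
Since $f,f_h\ge0$, we have $Y\le f|e_*|$ where $S=0$, and $-Y\le f|e_*|$ where $S=1$. Using (P2), \eqref{eq:weak}, the exchange symmetry and \eqref{eq:freq}, we get
\[
h^d\sum_{V_h}\psi(2S-1)\big(Q_h(f)-Q_h(f_h)\big)=\Sigma_h[Y\Delta(\psi S)]\le2\Sigma_h[\psi_*f_*|e|]\le C_4|e|_1 ,
\]
where $C_4\lesssim\sup_t\|f\|_{0,d+4}$. By Theorem~\ref{thm:acc}(ii), for every $K$ we have $\frac{\mathrm d}{\mathrm dt}|e|_1\le C_4|e|_1+C_Kh^K$ almost everywhere. Hence
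\begin{equation}\label{eq:gron}
|e(t)|_1\le C_Kh^K\exp(C_4t),\qquad\text{with $C_4$ independent of $K$.}
\end{equation}

\emph{Step 2: long times.} Let $T=K|\log h|/(C_4+\lambda)$ and $K'=K\lambda/(C_4+\lambda)$. By \eqref{eq:decay} and \eqref{eq:gron},
\[
\sup_{t\le T}|e(t)|_1+|f_h(T)-M_\infty|_1+\sup_{t\ge T}|f(t)-M_\infty|_1\lesssim h^{K'}.
\]
By (P2) and (P3), the relative entropy
\[
H(t)=h^d\sum_{V_h}\big(f_h\log(f_h/M_\infty)-f_h+M_\infty\big)
\]
is non-increasing. Its summand lies between $(\sqrt{f_h}-\sqrt{M_\infty})^2$ and $|f_h-M_\infty|(1+\log_+(f_h/M_\infty))$. Since $\log_+(f_h/M_\infty)\lesssim|\log h|+\jb v^2$, we obtain $H(t)\le H(T)\lesssim h^{K'-1}$ for $t\ge T$. The Cauchy--Schwarz inequality and $\jb v^2\le2/h$ then give
\[
|f_h(t)-M_\infty|_1\lesssim h^{-1}H(t)^{1/2}\lesssim h^{(K'-3)/2},\qquad t\ge T .
\]
Since $K'$ is arbitrary, $\sup_t|e(t)|_1$ decays faster than any power of $h$. The norm in the theorem is at most a fixed power of $1/h$ times $|e|_1$, which completes the proof. \qed

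\section{Proof of Theorem \ref{thm:kn}}\label{sec:kn}
Let $Q(\cdot,\cdot)$ be the symmetric bilinear form of $Q$. Put $N(\phi,\psi)=M^{-1}Q(M\phi,M\psi)$ and $L\phi=-2N(1,\phi)$, and define $N_h$ and $L_h$ in the same way. Then \eqref{eq:DVM} becomes
\[
\mathcal T\phi_h=\ve^{-1}N_h(\phi_h,\phi_h),\qquad\mathcal T=\partial_t+\ve^{-1}v\cdot\nabla_x+\ve^{-2}L_h .
\]
By \eqref{eq:weak}, $L_h$ is symmetric and $(L_h\phi,\phi)=D(\phi)$.

From now on, functions of $v$ take values in the algebra $H^s(\T^d)$, and $(\cdot,\cdot)$, $\|\cdot\|$ and $D$ include the $H^s$ inner product. Inequalities \eqref{eq:far} and \eqref{eq:gap} remain true, mode by mode. Put
\[
|\phi|_\infty=\max_{V_h}\jb v^{(d+2)/2}M^{1/2}\|\phi\|_{H^s},\qquad
\|S\|_*=\sup_{D(\psi)\le1}(S,\psi)\quad\text{when }PS=0 .
\]
Then $|\phi|_\infty^2\lesssim h^{-\kappa}\|\phi\|^2$, and $\|S\|_*^2\lesssim h^{-\kappa}\|S\|^2$ by \eqref{eq:gap}. Let $K=k+2\kappa$, take $m$ large in terms of $K$, and write $a(t)=\tn{\phi(t)}_m$. We need three estimates.
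\begin{itemize}
\item For any functions $\psi_1,\psi_2$ on $V_h$,
\begin{equation}\label{eq:nl}
\|N_h(\psi_1,\psi_2)\|_*^2\lesssim|\psi_1|_\infty^2\big(D(\psi_2)+\|\psi_2\|^2\big).
\end{equation}
\item There is $\tilde\phi$ with $\|\tilde\phi-\phi\|+|\tilde\phi-\phi|_\infty\lesssim h^Ka(t)$ such that
\begin{equation}\label{eq:app}
\mathcal T\tilde\phi=\ve^{-1}N_h(\tilde\phi,\tilde\phi)+\ve^{-1}S_0+\varrho,\qquad
\int_0^T\big(h^\kappa\|S_0\|_*^2+\|\varrho\|^2\big)\dd t\lesssim h^{2K},
\end{equation}
where $PS_0=0$ and $\varrho$ has zero mean in $x$.
\item There is a quadratic form $\cE(e)\asymp\|e\|^2$ with the following property. If $\mathcal Te=\ve^{-1}S-\varrho$, where $PS=0$ and $\varrho$ has zero mean in $x$, then
\begin{equation}\label{eq:hypo}
\frac{\mathrm d\cE}{\mathrm dt}+\frac{D(e)}{2\ve^2}+ch^\kappa\|e\|^2\le2\|S\|_*^2+Ch^{-\kappa}\|\varrho\|^2+h^\kappa\|e(0)\|^2 .
\end{equation}
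\end{itemize}
The constants in \eqref{eq:nl} and \eqref{eq:hypo} depend only on $d$, $s$ and $B$.

These estimates imply the theorem. The error $e=\phi_h-\tilde\phi$ satisfies $\|e(0)\|\lesssim h^K$, and \eqref{eq:hypo} applies with $S=N_h(2\tilde\phi+e,e)-S_0$. For small $h$, and as long as $\|e\|\le h^{\kappa+1}$, \eqref{eq:nl} gives
\[
\|S\|_*^2\le C(d,s,B)\,(a^2+h^{\kappa+2})\big(D(e)+\|e\|^2\big)+2\|S_0\|_*^2 .
\]
Since $a\le c_0/\ve$, the terms containing $D(e)$ or $h^{\kappa+2}$ are absorbed by the left side of \eqref{eq:hypo} when $c_0$ and $h$ are small. What remains is
\[
\frac{\mathrm d\cE}{\mathrm dt}+c'h^\kappa\cE\lesssim a^2\cE+\|S_0\|_*^2+h^{-\kappa}\|\varrho\|^2+h^\kappa\|e(0)\|^2 .
\]
As $\int a^2\le A^2$, Gronwall's lemma gives $\|e\|^2\lesssim h^{2K-\kappa}$, uniformly in $t$ and $\ve$. For small $h$ this improves the assumed bound $\|e\|\le h^{\kappa+1}$. The estimate therefore holds on $[0,T)$, which proves the theorem.

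\subsection{Proof of \eqref{eq:nl}}
By \eqref{eq:weak} and the exchange symmetry,
$(N_h(\psi_1,\psi_2),\psi)=\frac12\Sigma_h[MM_*(\psi_{1*}\psi_2,\Delta\psi)_{H^s}]$.
The Cauchy--Schwarz inequality and \eqref{eq:freq} give
\[
\|N_h(\psi_1,\psi_2)\|_*^2\lesssim\Sigma_h\big[MM_*\|\psi_{1*}\|_{H^s}^2\|\psi_2\|_{H^s}^2\big]\lesssim|\psi_1|_\infty^2\,\|\jb v^{\gamma/2}\psi_2\|^2 .
\]
Now apply \eqref{eq:far}. \qed

\subsection{Proof of \eqref{eq:app}}
Let $\tilde\phi=\phi|_{V_h}+\pi$, where $\pi(t,x,\cdot)\in\Inv$ is chosen so that the moment defect
\[
\mathcal R(\phi;p)=h^d\sum_{V_h}M\tilde\phi\,p-\int M\phi\,p\dd v
\]
vanishes for all $p\in\Inv$. This is a moment-preserving projection in the sense of \cite{PRey}, and it is linear in $\phi$. By Poisson summation and the decay beyond $|v|=h^{-1/2}$, the trapezoidal rule on $V_h$ integrates $M\phi p$ with error $\lesssim h^K\tn\phi_m$ in $H^{s+1}$, for each fixed polynomial $p$. In particular, the discrete Gram matrices of polynomials converge to the Gaussian ones. So $\pi$ is well defined, and its coefficients and $\mathcal R(\phi;p)$ are $\lesssim h^K\tn\phi_m$ in $H^{s+1}$.

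Define $\varrho$ and $\ve^{-1}S_0$ by applying $P$ and $1-P$ to $\mathcal T\tilde\phi-\ve^{-1}N_h(\tilde\phi,\tilde\phi)$. Since $L$ and $L_h$ vanish on $\Inv$,
\[
S_0=(1-P)\big[v\cdot\nabla_x\pi+\ve^{-1}(L_h-L)\phi^\perp+(N-N_h)(\phi,\phi)\big]-N_h(\tilde\phi+\phi,\pi).
\]
With $g=M^{1/2}\phi$, the integrand of $M^{1/2}N(\phi,\phi)$ is $M_*^{1/2}(g'g'_*-gg_*)$. Pair it with a unit vector of $H^s$ and apply \eqref{eq:cons} as in the proof of Theorem~\ref{thm:acc}(ii). After polarization this gives
\[
\|(N_h-N)(\psi_1,\psi_2)\|\lesssim h^K\tn{\psi_1}_m\tn{\psi_2}_m ,
\]
which also covers $L_h-L$. Together with \eqref{eq:nl}, we obtain
\[
\|S_0\|_*\lesssim h^{K-\kappa/2}\big(a+a^2+\ve^{-1}\tn{\phi^\perp}_m\big).
\]
By (H1), this is the required bound on $S_0$.

The local conservation laws of \eqref{eq:BE} give, for $\psi\in\Inv$,
\[
h^d\sum_{V_h}M\varrho\,\psi=\ve^{-1}\sum_j\partial_{x_j}\mathcal R(\phi;v_j\psi).
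\]
So $\varrho$ has zero mean. Split $\phi=\phi^\perp+\phi^\parallel$ with $\phi^\parallel\in\Inv$. The first part contributes $\lesssim\ve^{-1}h^K\tn{\phi^\perp}_m$. For the second part, note that modulo $\Inv$ each $v_j\psi$ is a combination of traceless quadratic forms and $v_j|v|^2$. By the cubic symmetry of $V_h$, traceless forms are orthogonal to $\Inv$ in both the discrete and the continuous inner products, so they contribute nothing. By parity,
\[
\mathcal R(\phi^\parallel;v_j|v|^2)=\Big(\frac{\sum_{V_h}Mv_1^2|v|^2}{\sum_{V_h}Mv_1^2}-(d+2)\Big)u_j .
\]
The factor in parentheses is $O(e^{-c/h})$, by Poisson summation for the Gaussian. Hence
\[
\|\varrho\|\lesssim\ve^{-1}h^K\tn{\phi^\perp}_m+\ve^{-1}e^{-c/h}\|\operatorname{div}u\|_{H^s}.
\]
By (H1) and either alternative in (H2), $\int_0^T\|\varrho\|^2\dd t\lesssim h^{2K}$. \qed

\subsection{Proof of \eqref{eq:hypo}}
The basic energy estimate is
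\begin{equation}\label{eq:en}
\frac{\mathrm d}{\mathrm dt}\|e\|^2+\ve^{-2}D(e)\le\|S\|_*^2+2\|\varrho\|\,\|e\| .
\end{equation}
To control $Pe$ we use a compensating function in the sense of Kawashima \cite{Ka}. For the moment, consider functions of $v$ alone. For a unit vector $\theta$, let $X$ be multiplication by $v\cdot\theta$, and let $P_0$ be the orthogonal projection onto constants. For small $\beta>0$ put
\[
U=PX(1-P)+\beta P_0X,\qquad\mathcal K_\theta=U-U^* .
\]
Let $\psi\in\Inv$, $\psi_0=P_0\psi$ and $\psi_1=\psi-\psi_0$. Since $X\psi_0\in\Inv$ and $P_0X\psi_0=0$,
\[
(\mathcal K_\theta X\psi,\psi)=\|(1-P)X\psi_1\|^2+\beta(X\psi,X\psi_0)-\beta\|P_0X\psi_1\|^2 .
\]
As $d\ge2$, the only $\psi\in\Inv$ with $X\psi\in\Inv$ are the constants. By convergence of the Gram matrices, the first term is $\gtrsim\|\psi_1\|^2$, uniformly in $\theta$ and in small $h$. For a small fixed $\beta$, the whole expression is therefore $\gtrsim\|\psi\|^2$.

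The operator $\mathcal K_\theta$ is a finite sum of terms $p_1(\cdot,p_2)$, where $p_1,p_2$ are polynomials of degree at most three with uniformly bounded coefficients. Such polynomials satisfy $D(p_2)\lesssim1$ by \eqref{eq:freq}. Consequently, $\mathcal K_\theta$ and $\mathcal K_\theta X$ are uniformly bounded, and for all complex-valued $\psi$ on $V_h$,
\begin{gather*}
\operatorname{Re}(\mathcal K_\theta X\psi,\psi)\ge c\|\psi\|^2-C\|(1-P)\psi\|^2,\\
\|\mathcal K_\theta L_h\psi\|^2\lesssim D(\psi),\qquad\|\mathcal K_\theta S\|\lesssim\|S\|_* .
\end{gather*}

Let $\hat e_n$ be the Fourier coefficients of $e$ in $x$, and define the real quadratic form
\[
\mathcal J(e)=\sum_{n\ne0}\jb n^{2s}|n|^{-1}\big(-i\mathcal K_{n/|n|}\hat e_n,\hat e_n\big),\qquad|\mathcal J(e)|\lesssim\|e\|^2 .
\]
With $\theta=n/|n|$, the equation reads
\[
\ve\partial_t\hat e_n=-i|n|X\hat e_n-\ve^{-1}L_h\hat e_n+\hat S_n-\ve\hat\varrho_n .
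\]
Moreover, $P\hat e_0$ is constant in time. The three bounds on $\mathcal K_\theta$, Young's inequality and \eqref{eq:gap} give
\begin{equation}\label{eq:Jest}
\ve\frac{\mathrm d\mathcal J}{\mathrm dt}+c\|e\|^2\le C\big(h^{-\kappa}\ve^{-2}D(e)+\|S\|_*^2+\|\varrho\|^2+\|e(0)\|^2\big).
\end{equation}
Set $\cE=\|e\|^2+c_2h^\kappa\ve\mathcal J$ with $c_2$ small. Add $c_2h^\kappa$ times \eqref{eq:Jest} to \eqref{eq:en}, and apply Young's inequality to $\|\varrho\|\,\|e\|$. This proves \eqref{eq:hypo}. \qed

\section{Conclusions}\label{sec:concl}
Positivity, exact conservation and the H-theorem are compatible with spectral accuracy for the Boltzmann collision operator. For quadratic schemes on a Cartesian grid, the best possible local error for analytic data is root-exponential in $1/h$, and the model \eqref{eq:Qh}, \eqref{eq:Gamma} attains it. Its structure yields error estimates that are uniform in time and, for well-prepared flows near equilibrium, in the Knudsen number.

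Several questions remain. Optimality is proved only in the analytic class, and we do not know whether the order $r/2$ for $C^r$ data can be raised. Only the velocity variable is discretized here. We also make no claim about computational cost: the model has $O(h^{-3d/2})$ velocities, and its fast evaluation and numerical comparison with Fourier methods are left for future work.

\end{document}
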